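\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{thmmain}{Theorem~\ref{main}}
\newtheorem*{thmp}{Theorem~\ref{pgroup}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Generalized torsion for simple Engel groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F45, 20F60; Secondary 16N40, 20E32, 20F50}
\keywords{generalized torsion, Engel group, bi-orderable group, simple group, nil algebra}

\begin{abstract}
An element $g\ne 1$ of a group is a \textit{generalized torsion element} when the identity is a non-empty product of conjugates of $g$.
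For each $d\ge 2$, we construct a torsion-free simple group in which any $d$ elements generate a nilpotent subgroup, and in which every non-trivial element is a generalized torsion element.
Hence torsion-free Engel groups need not be bi-orderable, which answers a question posed by Kokorin in 1966.
In characteristic $p$, the construction gives infinite simple $p$--groups in which any $d$ elements generate a finite subgroup.
This answers a question posed by Shunkov in 1973.
\end{abstract}

\maketitle

\section{Introduction}

An element $g\neq 1$ of a group $G$ is a \textit{generalized torsion element} when the identity can be written as a non-empty product of conjugates of $g$.
We call $G$ \textit{bi-orderable} when it carries a total order preserved by multiplication on both sides.
In such an order all conjugates of $g$ lie on the same side of the identity, so a single generalized torsion element rules out bi-orderability.

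A group is an \textit{Engel group} if, for any elements $x$ and $y$, the sequence of commutators $[x,y]$, $[[x,y],y]$, $[[[x,y],y],y],\dots$ reaches the identity.
Nilpotent groups are Engel groups, and torsion-free nilpotent groups are bi-orderable \cite{MR}.
In 1966 Kokorin asked whether the Engel condition is enough \cite[Problem 2.24]{Kou}.

\begin{problem}\label{kokorin}
Is every torsion-free Engel group bi-orderable?
\end{problem}

Let us say that a group, or an associative algebra, is \textit{$d$--locally nilpotent} if any $d$ of its elements generate a nilpotent subgroup, or subalgebra.
For $d\ge 2$, a $d$--locally nilpotent group is an Engel group.
Golod \cite{Go} constructed finitely generated $d$--locally nilpotent groups which are not nilpotent.
His torsion-free examples are residually torsion-free nilpotent, and therefore bi-orderable.
Kim and Rhemtulla \cite{KR} proved that a bi-orderable Engel group is nilpotent if the above sequences reach the identity in a bounded number of steps.

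There are torsion-free groups with plenty of generalized torsion, for instance Osin's groups with two conjugacy classes \cite{Os}.
But short relations, such as those which hold there, are not available to us.

\begin{proposition}\label{short}
In a torsion-free $d$--locally nilpotent group, a non-empty product of at most $d$ conjugates of an element $g\ne1$ is never the identity.
\end{proposition}

\begin{proof}
After conjugating, we may assume that the first factor is $g$.
Then $g$ and the remaining conjugating elements generate a torsion-free nilpotent group, which is bi-orderable.
\end{proof}

Our main result shows that long relations can exist for all elements at once.

\begin{theorem}\label{main}
For every $d\ge 2$, there is a countable, torsion-free, non-abelian simple group which is $d$--locally nilpotent, and in which every non-trivial element is a generalized torsion element.
\end{theorem}

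Passing to the subgroup generated by one element and the conjugating elements of one relation, we obtain a negative answer to Problem~\ref{kokorin} even for finitely generated groups.

\begin{corollary}\label{fg}
There is a finitely generated torsion-free Engel group which is not bi-orderable.
\end{corollary}

By a theorem of Mal'cev, a simple locally nilpotent group has prime order; see \cite[Section 12.1]{Ro}.
A group is \textit{binary finite} if any two elements generate a finite subgroup.
In 1973 Shunkov asked whether every binary finite $2$--group of order greater than two fails to be simple \cite[Problem 4.74(b)]{Kou}.
Our construction answers this in the negative as well.

\begin{theorem}\label{pgroup}
For every prime $p$ and every $d\ge2$, there is a countably infinite simple $p$--group in which any $d$ elements generate a finite subgroup.
\end{theorem}

We are not aware of an earlier solution to either problem, or of an earlier example of a non-abelian simple Engel group.

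Motegi and Teragaito \cite{MT} find generalized torsion in knot groups in two steps.
They decompose a commutator with a positive word into conjugates of a single commutator.
Then they carry the resulting relation to quotient groups, where only non-triviality remains to be checked.
Both steps have parallels here.
In Section~\ref{sec:comm}, an elementary special case of their decomposition is used to absorb arbitrarily high powers of $[g,v]$ into one conjugate of $g$, which gives a criterion for generalized torsion.
In Section~\ref{sec:alg}, we impose one relation on a free algebra, add all the nilpotency relations, and check that a generator survives.
The groups, defined in Section~\ref{sec:groups}, consist of matrices over the resulting simple algebra.

The closest earlier work is Smoktunowicz's construction of a simple nil algebra over any countable field \cite{Sm1}, that is, of a simple $1$--locally nilpotent algebra.
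This property does not suffice here, because the adjoint group of a nil ring need not be an Engel group \cite{Sm2}.
Theorem~\ref{algebra} extends her theorem to every $d$, and its proof does not depend on \cite{Sm1}.

\section{Powers of commutators}\label{sec:comm}

Our conventions are $[x,y]=x^{-1}y^{-1}xy$ and $x^y=y^{-1}xy$, so that $x^y=x[x,y]$.
The first lemma is the decomposition of \cite[Section 2]{MT} for the word $v^j$.

\begin{lemma}\label{power}
If $v$ commutes with $[g,v]$, then $[g,v^j]=[g,v]^j$ for all $j\in\mathbb Z$.
\end{lemma}

\begin{proof}
For $j\ge 1$, the identity $[x,yz]=[x,z][x,y]^z$ gives
\[
[g,v^j]=[g,v]\,[g,v]^v\cdots[g,v]^{v^{j-1}}=[g,v]^j .
\]
It also gives $1=[g,v^{-j}][g,v^j]^{v^{-j}}=[g,v^{-j}][g,v]^j$.
\end{proof}

The next fact is well known.

\begin{lemma}\label{bounded}
If $N=\langle x,y\rangle$ is nilpotent, then $N=(\langle x\rangle\langle y\rangle)^M$ for some $M\ge1$.
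\end{lemma}

\begin{proof}
We use induction on the class $c$, the abelian case being clear.
For $c\ge2$, the subgroup $\gamma_c(N)$ is central and is generated by finitely many commutators $[w,z]$ with $w\in\gamma_{c-1}(N)$ and $z\in\{x,y\}$.
By Lemma~\ref{power}, $[w,z]^j=[w,z^j]$.
This is a product of powers of $x$ and $y$ whose number of factors is bounded independently of $j$.
So $\gamma_c(N)\subset(\langle x\rangle\langle y\rangle)^{M'}$ for some $M'$, and the inductive hypothesis for $N/\gamma_c(N)$ finishes the proof.
\end{proof}

\begin{proposition}\label{criterion}
Let $G$ be a non-abelian simple group which is $2$--locally nilpotent, and let $1\ne g\in G$.
Suppose that $G$ is generated by
\[
X_g=\{v\in G\mid v \text{ commutes with } [g,v]\}.
\]
Then $g$ is a generalized torsion element.
\end{proposition}

\begin{proof}
Write $x\le y$ if $x^{-1}y$ is a possibly empty product of conjugates of $g$.
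This relation is reflexive, transitive, and invariant under multiplication on both sides.
Hence inequalities can be multiplied and conjugated.

Let $v\in X_g$.
By Lemma~\ref{power}, $g[g,v]^{-j}=g^{v^{-j}}\ge1$, and so
\begin{equation}\label{small}
[g,v]^j\le g\qquad\text{for all } j\in\mathbb Z .
\end{equation}
In particular, $g^{v^{\pm1}}=g[g,v]^{\pm1}\le g^2$.
By induction, $g^w\le g^{2^l}$ whenever $w$ is a word of length $l$ in the elements of $X_g$ and their inverses.

Let $B$ be the set of $x\in G$ for which there is $M\ge 1$ with $x^j\le g^M$ for all $j\in\mathbb Z$.
Since $X_g$ generates $G$, the previous paragraph shows that $B$ is invariant under conjugation.
If $x,y\in B$, then Lemma~\ref{bounded} bounds all elements of $\langle x,y\rangle$ from above by a single power of $g$.
Thus $B$ is a normal subgroup.

As $g$ is not central, $[g,v]\ne1$ for some $v\in X_g$, and this commutator lies in $B$ by \eqref{small}.
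Therefore $B=G$, and so $g^{M+1}\le g^M$ for some $M$.
This says that $g^{-1}$ is a product of conjugates of $g$.
\end{proof}

\section{Simple algebras which are $d$--locally nilpotent}\label{sec:alg}

Algebras are associative and need not have an identity.
We write $A^1$ for $A$ with an identity adjoined.
Expressions such as $H^2$ and $HaH$ denote sets of finite sums of products.
This section is devoted to the following theorem.

\begin{theorem}\label{algebra}
Let $k$ be a countable field and $d\ge1$.
There is a countable $k$--algebra $H\neq0$ with the following properties.
\begin{enumerate}
\item $HaH=H$ for every non-zero $a\in H$.
\item $H$ is $d$--locally nilpotent.
\item For every finite set $T\subset H$, each element of $H$ is a sum of elements $x\in H$ such that $xtx=0$ for all $t\in T$.
\end{enumerate}
\end{theorem}

We need a weak form of a theorem of Flanders \cite{Fl}.

\begin{lemma}\label{rank}
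Let $k$ be an infinite field and $c\ge 0$.
A linear subspace $\mathcal E\subset M_D(k)$ of codimension at most $c^2$ contains a matrix of rank at least $D-c$.
\end{lemma}

\begin{proof}
Let $\alpha\in\mathcal E$ have the maximal rank $r$.
After changing bases, we may assume that $\alpha=\mathrm{diag}(I_r,0)$.
Take $\beta\in\mathcal E$ and $i,j>r$.
The minor of $z\alpha+\beta$ with rows $1,\dots,r,i$ and columns $1,\dots,r,j$ vanishes for every $z\in k$.
It is a polynomial in $z$ in which $z^r$ has coefficient $\beta_{ij}$.
Hence $\beta_{ij}=0$, and $\mathcal E$ has codimension at least $(D-r)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{algebra}]
Properties (1)--(3) depend only on the ring structure.
Replacing $k$ by its algebraic closure, we may therefore assume that it is infinite.

Put $K=2^{14}d$ and $m=2K$.
Let $F$ be the free $k$--algebra without identity on the generators $b,r_1,\dots,r_m,s_1,\dots,s_m$, and set
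\[
\rho=b-\sum_{i=1}^m r_ib^2s_i .
\]
The use of such a relation to produce a simple ring goes back to S\k{a}siada \cite{SC}; see also \cite{Sm1}.
For $\omega=(i_1,\dots,i_h)\in\{1,\dots,m\}^h$, put $|\omega|=h$ and
\[
R_\omega=r_{i_1}\cdots r_{i_h},\qquad L_\omega=(bs_{i_h})\cdots(bs_{i_1}).
\]
List the elements of $F$ as $t_1,t_2,\dots$, and the $d$--element subsets of $F$ as $S^{(0)},S^{(1)},\dots$.
Let $J$ be the ideal of $F$ generated by
\begin{itemize}
\item[(R1)] the element $\rho$;
\item[(R2)] the elements $L_\omega t_hR_\omega$, where $h\ge1$ and $|\omega|=h$;
\item[(R3)] all products of $3\cdot 2^{2^{\nu+1}}$ elements of $S^{(\nu)}$, where $\nu\ge0$.
\end{itemize}
Our main task is to show that $b\notin J$.
To this end we construct finite-dimensional right $F$--modules on which (R2) and (R3) act as zero, and on which $\rho$ has much smaller rank than $b$.
All linear maps act on the right of row vectors.

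Define vector spaces with ordered bases by $P_{-1}=0$ and
\begin{equation}\label{blocks}
P_n=V_n^0\oplus P_{n-1}\oplus V_n^1\oplus P_{n-1}\oplus V_n^2,\qquad V_n^i=k^{K^n}\qquad(n\ge0).
\end{equation}
Then $\dim P_n\le 4K^n$.
Unfolding \eqref{blocks}, we see $2^{n-j}$ \textit{copies} of $P_j$ in $P_n$ for $0\le j\le n$.
Unfolding it completely, we write $P_n$ as a direct sum of copies of the spaces $V_j^i$, ordered from left to right.
We call these summands \textit{cells}, and call $j$ the \textit{level} of a copy of $V_j^i$.
Finally, for $j\ge0$ put $S_j=S^{(\nu)}$, where $2^\nu$ is the largest power of $2$ dividing $j+1$.

\begin{claim}\label{modules}
Each $P_n$ $(n\ge0)$ has an $F$--module structure with the following properties.
\begin{itemize}
\item[(a)] Each generator maps each cell into the sum of the cells to its right. The generator $b$ preserves levels, $r_i$ lowers levels by one, and $s_i$ raises levels by one.
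\item[(b)] The element $b^2$ maps $V_n^0$ into $V_n^2$ with rank at least $K^n/2$.
\item[(c)] The element $\rho$ has rank at most $2^{n+1}$.
\item[(d)] For $0\le j\le n$, each element of $S_j$ commutes with the coordinate projection onto each copy of $P_j$.
\item[(e)] The elements \textup{(R2)} act as zero.
\end{itemize}
\end{claim}

\begin{proof}
On $P_0$, let all $r_i$ and $s_i$ act as zero.
Let $b$ act by the identity maps $V_0^0\to V_0^1\to V_0^2$ and as zero on $V_0^2$.
Then (a)--(e) hold.

Let $n\ge1$, suppose that $P_{n-1}$ has been treated, and put $D=K^n$.
By (b), the direct sum of $m$ copies of $b^2\colon V_{n-1}^0\to V_{n-1}^2$ has rank at least $mK^{n-1}/2=D$.
Hence there are linear maps $\iota_i\colon k^D\to P_{n-1}$ and $\kappa_i\colon P_{n-1}\to k^D$ such that
\begin{equation}\label{identity}
\sum_{i=1}^m\iota_i\,b^2\,\kappa_i=I_D,
\end{equation}
the image of $\iota_i$ lies in $V_{n-1}^0$, and $\kappa_i$ vanishes on every cell other than $V_{n-1}^2$.

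Let $\alpha_1,\dots,\alpha_4\in M_D(k)$ be matrices, to be chosen below.
With respect to \eqref{blocks}, let the generators act on $P_n$ by
\[
b\mapsto\begin{pmatrix}
0&0&\alpha_1\alpha_2&0&0\\
0&b&0&0&0\\
0&0&0&0&\alpha_3\alpha_4\\
0&0&0&b&0\\
0&0&0&0&0
\end{pmatrix},
\]
\[
r_i\mapsto\begin{pmatrix}
0&\alpha_1\iota_i&0&0&0\\
0&r_i&0&0&0\\
0&0&0&\alpha_3\iota_i&0\\
0&0&0&r_i&0\\
0&0&0&0&0
\end{pmatrix},\qquad
s_i\mapsto\begin{pmatrix}
0&0&0&0&0\\
0&s_i&\kappa_i\alpha_2&0&0\\
0&0&0&0&0\\
0&0&0&s_i&\kappa_i\alpha_4\\
0&0&0&0&0
\end{pmatrix}.
\]
Inside the matrices, $b$, $r_i$ and $s_i$ stand for their actions on $P_{n-1}$.

Property (a) holds for every choice of $\alpha_1,\dots,\alpha_4$.
Since $n-1$ is the top level of $P_{n-1}$, property (a) for $P_{n-1}$ gives $\iota_ib^2s_i=0$ and $r_ib^2\kappa_i=0$.
Together with \eqref{identity}, this shows that $\rho$ acts on $P_n$ as $\mathrm{diag}(0,\rho,0,\rho,0)$.
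So (c) also holds for every choice.

Properties (d) and (e) require certain matrix entries to vanish, and we count these entries.
Property (d) is trivial for $j=n$.
For $j<n$, it concerns entries of $d$ matrices whose row or column belongs to a copy of $P_j$.
Their number is at most
\[
2d\cdot 2^{n-j}\dim P_j\cdot\dim P_n\le 32d\,(2/K)^{n-j}D^2 .
\]
If $|\omega|=h$, then $L_\omega$ raises levels by $h$ and $R_\omega$ lowers them by $h$.
So an entry of $L_\omega t_hR_\omega$ can be non-zero only if its row and its column both have level at most $n-h$.
The cells of these levels have total dimension at most $4(2/K)^hD$.
Hence, for a given $h$, the number of entries to be considered in (e) is at most
\[
m^h\cdot16\,(2/K)^{2h}D^2=16\,(8/K)^hD^2 .
\]
Summing over $j$ and $h$, the total number of entries is at most
\begin{equation}\label{count}
\Bigl(\frac{64d}{K-2}+\frac{128}{K-8}\Bigr)D^2\le\frac{D^2}{64}.
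\end{equation}

Number the summands of \eqref{blocks} by $0,\dots,4$.
Every $f\in F$ acts by a block upper triangular matrix with diagonal blocks $0,f,0,f,0$.
So, by the inductive hypothesis, those of our entries which lie in or below the diagonal blocks already vanish.

Now let $\lambda<\mu$.
The $(\lambda,\mu)$ block of a monomial is a sum of products indexed by non-decreasing sequences from $\lambda$ to $\mu$.
In each sequence, exactly one step arrives at $\mu$ from a smaller index, and the corresponding factor is linear in $\alpha_\mu$.
The earlier factors involve only $\alpha_1,\dots,\alpha_{\mu-1}$, and the later ones are diagonal blocks.
Therefore, for every $f\in F$, the $(\lambda,\mu)$ block depends only on $\alpha_1,\dots,\alpha_\mu$, and it is linear in $\alpha_\mu$.

We choose $\alpha_1,\alpha_2,\alpha_3,\alpha_4$ in this order.
When we come to $\alpha_\mu$, the vanishing of our entries in block column $\mu$ is a system of homogeneous linear equations in $\alpha_\mu$.
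By \eqref{count}, there are at most $(D/8)^2$ equations.
Lemma~\ref{rank} provides a solution of rank at least $D-D/8$.
With these choices (d) and (e) hold.
Moreover, $\alpha_1\alpha_2\alpha_3\alpha_4$ has rank at least $D/2$, which gives (b).
\end{proof}

\begin{claim}\label{nil}
The elements \textup{(R3)} act as zero on every $P_n$.
\end{claim}

\begin{proof}
Fix $\nu$ and put $\ell=2^{\nu+1}$.
Call $j\ge 0$ \textit{marked} if $S_j=S^{(\nu)}$.
Any $\ell$ consecutive non-negative integers include a marked one.
Say that two cells of $P_n$ are equivalent if, for all marked $j\le n$, they lie in exactly the same copies of $P_j$.
By (d), the sum of the cells in an equivalence class is invariant under $S^{(\nu)}$.

Given a class, take the smallest copy of some $P_j$, with $j$ marked or $j=n$, which contains it.
A cell of level at most $j-\ell$ in this copy lies in a smaller copy with marked index.
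So the cells of the class have levels greater than $j-\ell$, and their number is at most
\[
3(1+2+\dots+2^{\ell-1})<3\cdot2^\ell .
\]
By (a), every element of $F$ moves each cell strictly to the right.
Hence any product of $3\cdot 2^\ell$ elements of $S^{(\nu)}$ annihilates every cell of the class.
\end{proof}

\begin{claim}\label{survive}
$b\notin J$.
\end{claim}

\begin{proof}
Otherwise $b=\sum_{l=1}^Mu_l\rho v_l+z$, where $u_l,v_l\in F^1$ and $z$ lies in the ideal generated by (R2) and (R3).
By Claims~\ref{modules} and \ref{nil}, $z$ acts as zero on every $P_n$.
Comparing ranks on $P_n$ gives $K^n/2\le 2^{n+1}M$ for all $n$, which is impossible since $K>2$.
\end{proof}

Among the ideals of $F$ which contain $J$ but not $b$, choose a maximal one, and let $A$ be the quotient of $F$ by it.
We keep the same symbols for images in $A$.
Put $H=A^1bA^1$.
This is a non-zero ideal which is contained in every non-zero ideal of $A$.
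It satisfies (2) by (R3).

By (R1), $b=\sum_i(r_ib)(bs_i)\in H^2$, so $H^2=H$.
If $0\neq a\in H$, then $A^1aA^1=H$, and hence $HaH=H(A^1aA^1)H=H^3=H$.
This proves (1).

For (3), it is enough to treat an element $ubv$ with $u,v\in A^1$.
Choose $h$ so large that, for every $t\in T$, the element $vtu$ is the image of one of $t_1,\dots,t_h$.
Applying (R1) repeatedly gives $b=\sum_{|\omega|=h}R_\omega bL_\omega$.
Thus $ubv$ is the sum of the elements $x_\omega=uR_\omega bL_\omega v\in H$ with $|\omega|=h$.
For $1\le l\le h$, the product $L_\omega t_lR_\omega$ has the factor $L_{\omega'}t_lR_{\omega'}$, where $\omega'$ consists of the first $l$ terms of $\omega$.
This factor vanishes by (R2).
Therefore
\[
x_\omega tx_\omega=uR_\omega b\,\bigl(L_\omega(vtu)R_\omega\bigr)\,bL_\omega v=0
\]
for all $t\in T$, and the proof of Theorem~\ref{algebra} is complete.
\end{proof}

\section{Generalized torsion in groups of elementary matrices}\label{sec:groups}

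Fix $d\ge2$ and a countable field $k$.
Let $H$ be given by Theorem~\ref{algebra}, with $9d$ in place of $d$.
By (1), $H^2=H$, and $aHa'\ne0$ for all non-zero $a,a'\in H$.
By (2), every element of $M_3(H)$ is nilpotent, so $1+M_3(H)$ is a subgroup of $GL_3(H^1)$.

Let $E_{ij}$ denote the matrix units.
We define $G(k,d)$ to be the group generated by the matrices
\[
e_{ij}(x)=1+xE_{ij}\qquad(x\in H,\ 1\le i,j\le3,\ i\ne j).
\]
They satisfy $e_{ij}(x)e_{ij}(y)=e_{ij}(x+y)$ and, for distinct $i,j,l$,
\begin{equation}\label{steinberg}
[e_{ij}(x),e_{jl}(y)]=e_{il}(xy).
\end{equation}

\begin{proposition}\label{simple}
The group $G=G(k,d)$ is countable, $d$--locally nilpotent, non-abelian and simple.
\end{proposition}

\begin{proof}
Countability is clear, and $G$ is non-abelian by \eqref{steinberg}.
Given $g_1,\dots,g_d\in G$, the entries of the matrices $g_i-1$ generate a nilpotent subalgebra $C$ of $H$.
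So $g_1,\dots,g_d$ lie in the nilpotent group $1+M_3(C)$.

Let $N\neq1$ be a normal subgroup of $G$.
We extract an elementary matrix from $N$ in the classical manner (cf.\ \cite{Ba}).
Permutations of the indices induce automorphisms of $G$, and we use them freely.

\begin{claim}\label{column}
After permuting the indices, $N$ contains an element $c\ne1$ such that the third column of $c-1$ is zero.
\end{claim}

\begin{proof}
Take $1\ne g=(g_{ij})\in N$.
Suppose first that $g$ is not diagonal, say $g_{l1}\ne0$ with $l\ne1$.
Since $g_{23}$ is nilpotent, there is a non-zero $y\in H$ with $yg_{23}=0$.
Choose $z\in H$ with $g_{l1}zy\ne0$, and put $x=zy$.
The $(l,2)$ entry of $ge_{12}(x)-e_{12}(x)g$ is $g_{l1}x\neq0$.
Hence
\[
c=[g,e_{12}(x)]=(1-g^{-1}xE_{12}g)(1+xE_{12})
\]
is non-trivial.
Since $xg_{23}=0$, the third column of $c-1$ is zero.

Suppose next that $g=\mathrm{diag}(1+a_1,1+a_2,1+a_3)$, say with $a_1\ne0$.
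Each commutator $[g,e_{12}(x)]$ lies in $e_{12}(H)$, so we only need one of them to be non-trivial.
If all are trivial, then $a_1x=xa_2$ for all $x\in H$.
Thus $H=Ha_1H\subset Ha_2=a_1H$.
This is impossible, because $a_1$ is nilpotent.
\end{proof}

\begin{claim}\label{elementary}
After permuting the indices, $N$ contains $e_{32}(a)$ for some $a\ne0$.
\end{claim}

\begin{proof}
For a row $\xi=(x,y)$ over $H$, put $u(\xi)=e_{31}(x)e_{32}(y)$.
Let $c$ be any element of $G$ such that $c-1$ has zero third column, and let $c_0$ be its upper left $2\times2$ block.
Direct multiplication gives
\begin{equation}\label{parabolic}
[u(\xi),c]=u\bigl(\xi(c_0-1)\bigr).
\end{equation}
Take $c$ as in Claim~\ref{column}.
If $c_0\ne1$, then \eqref{parabolic} is non-trivial for some $\xi$.
If $c_0=1$, then $c$ itself has the form $u(\xi)$.
In both cases $N$ contains some $u(x,y)\ne1$, and after exchanging the indices $1$ and $2$ if necessary, $x\neq0$.
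By \eqref{parabolic}, $[u(x,y),e_{12}(z)]=e_{32}(xz)$, and we choose $z\in H$ with $xz\ne0$.
\end{proof}

By Claim~\ref{elementary} and \eqref{steinberg}, $N$ contains
\[
\bigl[[e_{13}(x),e_{32}(a)],e_{23}(y)\bigr]=e_{13}(xay)
\]
for all $x,y\in H$.
Since $HaH=H$, it contains $e_{13}(H)$.
If $e_{ij}(H)\subset N$ and $l$ is the third index, then \eqref{steinberg} and $H^2=H$ show that $e_{il}(H)$ and $e_{lj}(H)$ lie in $N$.
Starting from $(1,3)$, these moves reach all six positions.
Hence $N=G$.
\end{proof}

We can now prove the main theorem.

\begin{thmmain}
For every $d\ge 2$, there is a countable, torsion-free, non-abelian simple group which is $d$--locally nilpotent, and in which every non-trivial element is a generalized torsion element.
\end{thmmain}

\begin{proof}
Let $G=G(\mathbb Q,d)$, to which Proposition~\ref{simple} applies.
Suppose that $(1+a)^n=1$ with $a\in M_3(H)$ and $n\ge1$.
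Then $a\bigl(n+\binom n2a+\cdots\bigr)=0$.
The second factor is invertible because $a$ is nilpotent, so $a=0$.
Thus $G$ is torsion-free.

Let $1\ne g\in G$, and let $T\subset H$ be the set of off-diagonal entries of $g$ and $g^{-1}$.
By Theorem~\ref{algebra}(3), $G$ is generated by the matrices $v=e_{ij}(x)$ such that $xtx=0$ for all $t\in T$.
For such a matrix,
\[
(v-1)\,g^{\pm1}\,(v-1)=x\,(g^{\pm1})_{ji}\,x\,E_{ij}=0 .
\]
Hence $(v-1)(v^g-1)=(v^g-1)(v-1)=0$.
It follows that $v$ commutes with $v^g$, and therefore with $[g,v]=(v^g)^{-1}v$.
So $X_g$ generates $G$, and $g$ is a generalized torsion element by Proposition~\ref{criterion}.
\end{proof}

In positive characteristic, the same groups are periodic.

\begin{thmp}
For every prime $p$ and every $d\ge2$, there is a countably infinite simple $p$--group in which any $d$ elements generate a finite subgroup.
\end{thmp}

\begin{proof}
Let $G=G(\mathbb F_p,d)$.
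For $a\in M_3(H)$, we have $(1+a)^{p^n}=1+a^{p^n}=1$ when $n$ is large, so $G$ is a $p$--group.
By Proposition~\ref{simple}, any $d$ elements generate a nilpotent $p$--group, which is finite because it is finitely generated.
The same proposition shows that $G$ is countable, non-abelian and simple.
No finite $p$--group is non-abelian and simple, so $G$ is infinite.
\end{proof}

\begin{remark}
The simple groups above are not finitely generated.
Indeed, let $g_1,\dots,g_n$ be non-trivial elements of $G(k,d)$, and let $C$ be the algebra generated by the matrices $g_i-1$.
Since $C$ is nil and finitely generated, Nakayama's lemma gives $C\ne C^2$.
So $g\mapsto(g-1)+C^2$ is a non-trivial homomorphism from $\langle g_1,\dots,g_n\rangle$ to a $k$--vector space.
In particular, $G(\mathbb Q,d)$ is locally indicable, and hence left-orderable \cite{BH}.

Our method therefore does not decide whether every torsion-free Engel group is left-orderable, or whether an infinite simple Engel group can be finitely generated.
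Nor does it address Problem~\ref{kokorin} for groups which satisfy an Engel identity of fixed length.
\end{remark}

\end{document}
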